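\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,mathtools,enumerate}
\usepackage[margin=1in]{geometry}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tF}{\widetilde F}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Maintheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Encoding AG codes below $N\log N$]{Encoding algebraic geometry codes on the Tsfasman--Vl\u{a}du\c{t}--Zink bound with $o(N\log N)$ operations}
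\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Li, Liu, Ma, Wan and Xing showed that several families of algebraic geometry codes of length $N$ can be encoded with $O(N\log N)$ field operations. In those families the alphabet grows with $N$. We treat asymptotically optimal codes over a fixed alphabet. For every square $q$, we encode algebraic geometry codes from the Garcia--Stichtenoth tower with $O(N(\log N)^{1/2+\varepsilon})$ operations. These codes attain the Tsfasman--Vl\u{a}du\c{t}--Zink bound at rates above $1/(\sqrt q-1)$. The exponent comes from a recent bound for Kronecker powers; with Yates's classical algorithm in its place, the same proof gives $O(N\log N)$. We also construct codes on this bound for which each entry of the generator matrix is computable with $(\log N)^{2+o(1)}$ operations, and we give quasi-linear encoders for general towers with steps of bounded degree.

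The main idea is to run a divide-and-conquer algorithm on truncated power series, and to use the Cartier operator to shrink the poles that it creates.
\end{abstract}

\section{Introduction}
Every linear code of length $N$ can be encoded with $O(N^2)$ field operations. For Reed--Solomon codes on suitable evaluation sets, the fast Fourier transform lowers this to $O(N\log N)$, but these codes need a large alphabet. Algebraic geometry (AG) codes keep good parameters over a fixed alphabet. We study how fast the asymptotically optimal ones can be encoded.

Let $F/\F_q$ be a function field of genus $g$, let $\cP$ be a set of $N$ rational places, and let $G$ be a divisor whose support avoids $\cP$. The AG code $C(\cP,G)$ consists of the vectors $(f(P))_{P\in\cP}$ with $f\in\cL(G)$. If $2g-1\le\deg G<N$, its rate $\rho$ and relative distance $\delta$ satisfy $\rho+\delta\ge 1-(g-1)/N$. For square $q$ this leads to the Tsfasman--Vl\u{a}du\c{t}--Zink (TVZ) bound \cite{TVZ}
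\begin{equation}\label{eq:tvz}
\rho+\delta\ge 1-\frac1{\sqrt q-1}-o(1).
\end{equation}
For $q\ge49$ it exceeds the Gilbert--Varshamov (GV) bound on an interval of rates.

An \emph{encoder} is a linear bijection from $\F_q^{\dim C}$ onto the code $C$. As in \cite{LLMWX}, we are free to choose the basis of $\cL(G)$. We count additions and scalar multiplications in $\F_q$, and constants that depend only on the code are precomputed. Throughout, $q$ is fixed, $p$ is its characteristic, and implied constants may depend on $q$.

\subsection{Related work}
Beelen, Rosenkilde and Solomatov \cite{BRS} gave quasi-linear encoders for codes on certain plane curves. Li, Liu, Ma, Wan and Xing \cite{LLMWX} reached $O(N\log N)$ when $q$ or $q-1$ is smooth. Their results cover plane Kummer and Artin--Schreier curves, and the $n$-th field of the Hermitian tower for $\sqrt q\ge2n$. None of these families has unbounded length over a fixed field.

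For fixed square $q$, the tower of Garcia and Stichtenoth \cite{GS} attains \eqref{eq:tvz}. Shum et al.\ \cite{SAKSD} compute a generator matrix in nearly cubic time, after which encoding is quadratic. Narayanan and Weidner \cite{NW} encode subcodes with $O(N^{1+(\omega-2)/k})$ operations, where $k\ge2$ and $\omega$ is the exponent of matrix multiplication. Their bound on $1-\rho-\delta$ is $(k\sqrt q+k-1)/(q-\sqrt q)$, which is more than $k$ times the loss in \eqref{eq:tvz}. Couveignes and Gasnier \cite{CG} used large unramified abelian covers to obtain codes beyond the GV bound with quasi-linear encoding. To our knowledge, no encoder with $N^{1+o(1)}$ operations was known for codes on the TVZ bound.

We also use recent work on Kronecker powers. OpenAI \cite{OA1,OA2} showed that Yates's algorithm for them is not optimal over $\mathbb C$. Tomar \cite{Tom} proved the bound over arbitrary fields that we quote in Subsection~\ref{ss:cost}.

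\subsection{Our results and comparisons}
Let $q=\kappa^2$. The Garcia--Stichtenoth tower consists of the fields $F_n=\F_q(x_0,\dots,x_n)$, where
\begin{equation}\label{eq:gs}
x_{i+1}^\kappa+x_{i+1}=\frac{x_i^\kappa}{x_i^{\kappa-1}+1}.
\end{equation}
Let $\cP$ be the set of places of $F_n$ at which $x_0$ takes a value $\alpha\in\F_q$ with $\alpha^\kappa+\alpha\ne0$. These are $N=(q-\kappa)\kappa^n$ rational places. Let $g$ be the genus of $F_n$, and put $K=\ddiv(dx_0)$.

\begin{Maintheorem}\label{main:1}
Fix a square $q$ and $\varepsilon,\eta>0$. Let $G$ be a divisor of $F_n$ whose support avoids $\cP$, with $\deg G<N$. Suppose that either
\begin{enumerate}[\rm(i)]
\item $\deg G\ge(2+2/p)g$, or
\item $G\ge K$ and $\deg G\ge(2+\eta)g$.
\end{enumerate}
Then $C(\cP,G)$ can be encoded with $O(N(\log N)^{1/2+\varepsilon})$ operations in $\F_q$.
\end{Maintheorem}

The proof is in Section~\ref{sec:gs}. It uses the preprint \cite{Tom} only as a black box for Kronecker powers. Without that preprint, it gives $O(N\log N)$.

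\begin{remark}
Let $G$ be $K$ plus a multiple of the pole of $x_0$. By (ii), we obtain codes satisfying \eqref{eq:tvz} at every rate strictly between $1/(\kappa-1)$ and $1-1/(\kappa-1)$. For every square $q\ge49$, this range includes rates at which the codes beat the GV bound. Compared with Main Theorem 2 of \cite{LLMWX}, the alphabet is fixed, the loss $n/\sqrt q$ in $\rho+\delta$ becomes $1/(\sqrt q-1)$, and the encoder is asymptotically faster.
\end{remark}

Our second result is slower by a logarithmic factor, but needs no precomputation.

\begin{Maintheorem}\label{main:2}
Let $q=\kappa^2$, and let $\ell$ be an integer with $\kappa\le\ell<q-2\kappa$. For all large $n$ there is a subcode of an AG code on $F_n$ that has length $N$ and rate $\ell/(q-\kappa)$ and satisfies \eqref{eq:tvz}. Without precomputation, it can be encoded with $N(\log N)^{2+o(1)}$ operations, and any entry of its generator matrix can be computed with $(\log N)^{2+o(1)}$ operations.
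\end{Maintheorem}

The proof is in Section~\ref{sec:explicit}. Section~\ref{sec:other} gives an encoder with $O(N\log N(\log\log N)^2)$ operations for general towers, including towers over fields of non-square order.

\begin{remark}
Our method does not reach divisors of degree at most $2g-2$, so it does not give \eqref{eq:tvz} at rates below $1/(\kappa-1)$. We do not estimate the cost of the precomputation in Main Theorem~\ref{main:1}.
\end{remark}

\subsection{Our techniques}
As in \cite{LLMWX}, we pass from a field $F$ to an extension $F(y)$ by writing $f=\sum_if_iy^i$ with $f_i\in F$. In \cite{LLMWX} the powers of $y$ form an integral basis away from one totally ramified place. This fails in the Garcia--Stichtenoth tower. There, each step creates unwanted poles of total degree comparable to $N$, and there are about $\log N$ steps. This is the loss that grows with $k$ in \cite{NW}.

We remove the loss by writing $f=\sum_{r<q}x_0^rf_r^q$. The functions $f_r$ are given by the Cartier operator, and their poles are about $q$ times smaller than those of $f$. Their expansions to precision $m$ can be read from the expansion of $f$ to precision $qm$. We keep all $q$ functions, so the amount of data does not change. Poles created far down the tower are divided by a large power of $q$, and their total contribution converges. (The Cartier operator was used to construct codes, for a different purpose, by Couvreur \cite{Cou}.)

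To gain speed, we cross many levels at once. We use the interpretation of the tower by Drinfeld modules, due to Elkies \cite{Elk}; see also \cite{BB}. After an auxiliary unramified extension, a long segment of the tower becomes elementary abelian, and crossing it reduces to Kronecker powers of fixed matrices.

Finally, the remaining errors lie at places that ramify over $\F_q(x_0)$. Reading the tower from its other end moves them to a disjoint set of places. The two computations together give the whole Riemann--Roch space.

\subsection{Organization of the paper}
Section~2 collects background. Section~3 develops the general steps of the encoder, and Section~4 instantiates them for the Garcia--Stichtenoth tower. Section~5 gives the explicit codes. Section~6 treats other towers.

\section{Preliminary}
\subsection{Function fields}\label{ss:ff}
See \cite{Sti} for standard facts. Put $F_0=\F_q(x)$ and fix a nonempty set $\cQ\subseteq\F_q$. We consider finite separable extensions $F/F_0$ in which the places $x=\alpha$, $\alpha\in\cQ$, split completely. Let $\cP_F$ be the set of places above these, let $d_F=[F:F_0]$, and let $g_F$ be the genus. We identify a divisor of a subfield with its conorm. The pole divisor of $x$ is $B$, and $K=\ddiv(dx)=\Diff(F/F_0)-2B$.

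At $P\in\cP_F$ we use the local parameter $t=x-x(P)$. The \emph{$m$-jet} of a function regular on $\cP_F$ is the list of its expansions modulo $t^m$ at all these places. An $S$-tuple of $m$-jets has \emph{volume} $Smd_F$. It consists of $|\cQ|$ times that many field elements.

Let $Y_0,Y_1$ be effective divisors with disjoint supports. A dimension count with the Riemann--Roch theorem gives
\begin{equation}\label{eq:sum}
\cL(A-Y_0)+\cL(A-Y_1)=\cL(A)\qquad\text{if }\deg(A-Y_0-Y_1)\ge2g_F-1.
\end{equation}

\subsection{The Cartier operator}
Let $m$ be a power of $p$. Every $f\in F$ is uniquely $f=\sum_{0\le r<m}x^rf_r^m$ with $f_r\in F$. The iterated Cartier operator is $\cC_m(f\,dx)=f_{m-1}\,dx$. It is independent of the separating element $x$ and commutes with separable extensions. It satisfies
\begin{equation}\label{eq:cart}
\cC_m(f^m\omega)=f\,\cC_m(\omega),\qquad \cC_m(df/f)=df/f,\qquad v_P(\cC_m\omega)\ge\lfloor v_P(\omega)/m\rfloor.
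\end{equation}
If $m$ is a power of $q$, then $\cC_m$ is $\F_q$-linear, and at $P\in\cP_F$ we have
\begin{equation}\label{eq:dec}
\cC_m\Big(\sum_ic_it^i\,dt\Big)=\sum_ic_{mi+m-1}t^i\,dt.
\end{equation}

The next lemma is well known; compare \cite{Tan}.

\begin{lemma}\label{lem:onto}
Let $D$ be a divisor of positive degree. Suppose that $p\deg D>2g_F-2$, or that $F$ is ordinary and $D\ge0$. Then $f\mapsto\cC_m(f\,dx)/dx$ maps $\cL(K+mD)$ onto $\cL(K+D)$.
\end{lemma}
\begin{proof}
The hypotheses pass from $D$ to $pD$, so we may take $m=p$. Let $\mathrm{Fr}$ be the absolute Frobenius of the curve. There is an exact sequence $0\to\mathcal B\to\mathrm{Fr}_*\Omega^1\to\Omega^1\to0$, whose last map is $\cC_p$. The sheaf $\mathcal B$ of locally exact differentials is a quotient of $\mathrm{Fr}_*\cO$. After twisting by $D$, it suffices to show that $H^1(\mathcal B(D))=0$. In the first case this group is a quotient of $H^1(\cO(pD))=0$. In the second it is a quotient of $H^1(\mathcal B)$, which vanishes on an ordinary curve.
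\end{proof}

\subsection{Fast algorithms}\label{ss:cost}
Multiplication by a fixed element of $\F_q[t]/(t^m)$ costs $M(m)=O(m\log m\log\log m)$ operations \cite{CK}. Expanding a polynomial of degree $O(m)$ in powers of $x-\alpha$ costs $O(M(m)\log m)$ operations \cite[Chapter 9]{GG}.

Put $J=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Call $\theta\in(0,1]$ \emph{admissible} if $J^{\otimes h}$ can be applied to a vector over $\F_q$ with $O(2^hh^\theta)$ operations. Yates's algorithm, which treats one tensor factor at a time, shows that $\theta=1$ is admissible. Every $\theta\in(1/2,1]$ is admissible by the following result.

\begin{theorem}[{\cite[Corollary 5.10(a)]{Tom}}]\label{thm:kron}
Let $A$ be an invertible nonmonomial $2\times2$ matrix over a field, and let $\varepsilon>0$. Then $A^{\otimes h}$ has a linear circuit of size $O(2^h(1+h)^{1/2+\varepsilon})$.
\end{theorem}

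From now on $\theta$ is admissible. For every fixed invertible $p\times p$ matrix $A$ over $\F_q$, the matrix $A^{\otimes h}$ can then be applied with $O(p^hh^\theta)$ operations. Indeed, $A$ is a product of monomial matrices and copies of $J\oplus I_{p-2}$. Kronecker powers of monomial matrices are monomial. Up to reordering, $(J\oplus I_{p-2})^{\otimes h}$ is a direct sum of matrices $J^{\otimes r}$ with $r\le h$, as in \cite{OA2}.

\subsection{The Garcia--Stichtenoth tower}\label{ss:gs}
For the tower \eqref{eq:gs}, put $x=x_0$, $\Omega=\{\beta\in\F_q:\beta^\kappa+\beta=0\}$ and $\cQ=\F_q\setminus\Omega$. Let $R$ be the sum of the pole of $x$ and the $\kappa$ places $x=\beta$, $\beta\in\Omega$, of $F_0$.

At a place of $F_j$ above $R$, equation \eqref{eq:gs} shows that $(x_0,\dots,x_j)$ takes values of the form $(0,\dots,0,\beta,\infty,\dots,\infty)$ with $\beta\in\Omega\setminus\{0\}$. The \emph{type} of the place is the index $\tau$ at which $\beta$ occurs. We set $\tau=-1$ if all values are $\infty$, and $\tau=j+1$ if all are $0$.

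We use the following known facts. For (T1)--(T3) see \cite{GS,AKSS} and the account in \cite[Sections 2--3]{NW}. For (T4) see \cite[Section 7.4]{Sti}, where the variables are rescaled by a constant.
\begin{enumerate}[(T1)]
\item Each $F_{j+1}/F_j$ is elementary abelian of degree $\kappa$, and the pole of $x$ is totally ramified. The places in $\cQ$ split completely. The places in $\cP_{F_n}$ correspond to the solutions of \eqref{eq:gs} in $\cQ^{n+1}$. The genus of $F_n$ is $(1-o(1))\kappa^{n+1}$.
\item All ramification over $F_0$, and all poles of the $x_i$, lie above $R$. A place of $F_j$ of type $\tau$ is unramified in $F_{j+1}$ if $j<2\tau$.
\item The substitution $x_i\mapsto1/x_{n-i}$ is an involution $\iota$ of $F_n$. It permutes $\cP_{F_n}$ and sends type $\tau$ to type $n-\tau$.
\item The Galois closure of $F_n/F_0$ has $p$-power degree and is \emph{weakly ramified}: a place with ramification index $e$ has different exponent $2(e-1)$.
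\end{enumerate}
Let $\tF$ be the union of these Galois closures. The places in $\cQ$ split completely in $\tF$. By (T4) and Hilbert's different formula, the second ramification groups are trivial. Hence the inertia groups of $\tF/F_0$ are killed by $p$. By transitivity of the different, every extension between two finite subextensions of $\tF/F_0$ is weakly ramified.

Let $F$ be such a subextension, and let $r_F$ be the total degree of its places above $R$. The Hurwitz formula gives
\begin{equation}\label{eq:genus}
g_F-1+r_F=\kappa d_F,\qquad\text{so}\qquad g_F\le\kappa d_F.
\end{equation}
In a weakly ramified Galois $p$-extension, the Deuring--Shafarevich formula for the $p$-rank \cite[Chapter 11]{HKT} coincides with the Hurwitz formula for the genus. Thus every $F_n$ is ordinary.

\section{Encoding of algebraic geometry codes}\label{sec:moves}
In this section, function fields are as in Subsection~\ref{ss:ff}, and $\gamma$ is a fixed positive integer.

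\begin{definition}
Let $Z\ge0$ be a divisor of $F$ whose support avoids $\cP_F$. A subspace $\cV\subseteq F^S$ is \emph{$(a,Z)$-close} if
\[\cL(aB-Z)^S\subseteq\cV\subseteq\cL(aB+Z)^S.\]
A linear circuit \emph{generates $\cV$ at precision $m$} if its outputs range over exactly the $m$-jets of the tuples in $\cV$.
\end{definition}

Closeness is preserved when we enlarge $Z$ or discard some of the $S$ components. We now give two kinds of \emph{moves} that transform close spaces. The first applies to an extension $E/F$ and a divisor $R'$ of $F$ with the following properties.

\medskip
\begin{center}\fbox{\begin{minipage}{0.9\textwidth}
\begin{center}\textbf{Properties (P)}\end{center}
\begin{enumerate}[(i)]
\item $E/F$ is Galois with group $(\mathbb Z/p\mathbb Z)^h$, $h\ge1$, and $g_F\le\gamma d_F$.
\item Every subextension of degree $p$ is weakly ramified.
\item $R'\ge B$, the support of $R'$ avoids $\cP_F$, and $E/F$ is unramified outside this support.
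\end{enumerate}
\end{minipage}}\end{center}
\medskip

\begin{lemma}[Artin--Schreier moves]\label{lem:as}
Assume {\rm(P)} and put $c_1=(p-1)(2\gamma+1)$. There is an $F$-linear bijection $\Theta:F^{p^h}\to E$ with the following properties.
\begin{enumerate}[\rm(a)]
\item For a divisor $Z$ of $F$, both $\Theta$ and $\Theta^{-1}$, applied blockwise, take $(a,Z)$-close spaces to $(a,Z+c_1hR')$-close spaces.
\item Both maps act on $m$-jets, preserve volume, and cost $O(h^\theta+M(m)/m)$ operations per unit of volume.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $E=F(y_1,\dots,y_h)$ with $y_i^p-y_i\in F$, so that the Galois group acts by the translations $y_i\mapsto y_i+b_i$, $b\in\F_p^h$.

We first reduce the poles of $y=y_i$. By (ii) and \cite[Lemma 3.7.7 and Proposition 3.7.8]{Sti}, for each place $Q$ of $F$ there is $z_Q\in F$ such that $(y-z_Q)^p-(y-z_Q)$ is regular at $Q$ if $Q$ is unramified in $F(y)$, and has a simple pole otherwise. We may take $z_Q=0$ for almost all $Q$. The divisor $2\gamma B$ is nonspecial. Hence there is $z\in F$ such that, at every $Q$, the pole of $z-z_Q$ is bounded by $2\gamma B$. Replacing $y$ by $y-z$, we may assume that $y_i\in\cL((2\gamma+1)R')$ for all $i$.

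Define $\Theta((f_r)_r)=\sum_rf_ry_1^{r_1}\cdots y_h^{r_h}$, where $r\in\{0,\dots,p-1\}^h$. These monomials lie in $\cL(c_1hR')$. The trace-dual basis of $1,y_i,\dots,y_i^{p-1}$ consists of the coefficients of $1-(Y-y_i)^{p-1}$, viewed as a polynomial in $Y$. The dual basis of the monomials consists of products of these coefficients, so it also lies in $\cL(c_1hR')$. For a divisor $A$ of $F$, the trace maps $\cL_E(A)$ into $\cL_F(A)$. Therefore
\[\Theta(\cL_F(A)^{p^h})\subseteq\cL_E(A+c_1hR'),\qquad\Theta^{-1}(\cL_E(A))\subseteq\cL_F(A+c_1hR')^{p^h}.\]
Applying these inclusions to $A=aB+Z$ and $A=aB-Z-c_1hR'$ proves (a).

For (b), fix $Q\in\cP_F$. At the places above $Q$, the expansions of $(y_i)_i$ are $(\xi_i+b_i)_i$ with $b\in\F_p^h$, for some $\xi_i\in\F_q[[t]]$. After translating $b$, we may assume that every $\xi_i$ is a unit. At $Q$, the matrix of $\Theta$ is the Kronecker product of the $p\times p$ matrices $((\xi_i+b)^r)_{b,r}$. The binomial theorem gives the factorization (the scaling used in \cite{ST})
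\[\big((\xi+b)^r\big)_{b,r}=V\,\diag(\xi^{-s})\,\Pi\,\diag(\xi^r),\qquad V=(b^s)_{b,s},\quad\Pi=\Big(\tbinom rs\Big)_{s,r}.\]
Here $V$ and $\Pi$ are fixed invertible matrices over $\F_p$. So the matrix at $Q$ is $V^{\otimes h}\Delta^{-1}\Pi^{\otimes h}\Delta$, where $\Delta$ is diagonal with unit entries. The diagonal factors cost $O(p^hM(m))$. The other two act separately on each of the $m$ coefficients and cost $O(mp^hh^\theta)$. The same holds for the inverse matrix.
\end{proof}

\begin{lemma}[Frobenius move]\label{lem:frob}
Let $\Phi:F\to F^q$ be the $\F_q$-linear bijection that sends $f=\sum_{r<q}x^rf_r^q$ to $(f_r)_r$. Let $Y$ be a divisor whose support avoids $\cP_F$, with $Y\ge B$ and $Y\ge\Diff(F/F_0)$. Then $\Phi$ takes $(qa,qZ)$-close spaces to $(a,Z+Y)$-close spaces. It takes $qm$-jets to $m$-jets, preserves volume, and costs $O(1)$ operations per unit of volume.
\end{lemma}
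\begin{proof}
We have $f_r\,dx=\cC_q(x^{q-1-r}f\,dx)$. The statements about jets and cost follow from \eqref{eq:dec}.

If $f\in\cL(qA)$, the divisor of $x^{q-1-r}f\,dx$ is at least $-qA-(q+1)B\ge-q(A+2B)$. By \eqref{eq:cart}, the divisor of $f_r\,dx$ is at least $-A-2B$. Since $K=\Diff(F/F_0)-2B$, we get $f_r\in\cL(A+Y)$. Conversely, if all $f_r$ lie in $\cL(A-Y)$, then $f\in\cL(qA-qY+(q-1)B)\subseteq\cL(qA)$. Take $A=aB+Z$ in the first implication and $A=aB-Z$ in the second.
\end{proof}

The next two lemmas lead from multiples of $B$ to a prescribed code.

\begin{lemma}\label{lem:mult}
Put $d=d_F$ and assume $g_F\le\gamma d$. Let $Z\ge0$ and $G'$ have supports avoiding $\cP_F$, and assume $\deg G'\ge2\deg Z+(8\gamma+6)d$. Then there are an integer $a>0$ with $0\le\deg G'-ad<\deg Z+(3\gamma+3)d$, and functions $w_0,w_1$ regular on $\cP_F$, such that every $(a,Z)$-close $\cV\subseteq F$ satisfies
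\[\cL(G'-2Z)\subseteq w_0\cV+w_1\cV\subseteq\cL(G').\]
\end{lemma}
\begin{proof}
Choose $a$ so that $H=G'-aB-Z$ has degree in $[(3\gamma+2)d,(3\gamma+3)d)$. Choose $b\ge0$ so that $H-bB$ has degree in $[\gamma d,(\gamma+1)d)$, and take $0\ne w_0\in\cL(H-bB)$. The support of the effective divisor $Y_0=H+\ddiv(w_0)$ has degree less than $(\gamma+2)d$. Subtracting this support from $H$ leaves a nonspecial divisor. So there is $w_1\in\cL(H)$ for which $Y_1=H+\ddiv(w_1)$ is disjoint from $Y_0$. Now $\cL(G'-2Z-Y_i)\subseteq w_i\cV\subseteq\cL(G')$, and \eqref{eq:sum} applies.
\end{proof}

\begin{lemma}\label{lem:last}
Let $G=K+D$ have support avoiding $\cP_F$, with $D$ as in Lemma~\ref{lem:onto}, and let $m$ be a power of $q$. A circuit that generates $\cL(K+mD)$ at precision $m$ yields an encoder for $C(\cP_F,G)$ of no greater size.
\end{lemma}
\begin{proof}
At each place keep only the coefficient of $t^{m-1}$. By \eqref{eq:dec} and Lemma~\ref{lem:onto}, the resulting linear map has image $C(\cP_F,G)$. Choose input coordinates whose images form a basis of the code, and set the other inputs to zero.
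\end{proof}

\section{Instantiation: the Garcia--Stichtenoth tower}\label{sec:gs}
We use the notation of Subsection~\ref{ss:gs}. By \eqref{eq:genus} we may take $\gamma=\kappa$.

\subsection{The Galois group}
Let $\Lambda=\F_\kappa[[T]]$. The next proposition is a form of the modular interpretation in \cite{Elk,BB}. We prove the exact statement that we need.

\begin{proposition}\label{prop:gal}
There is an embedding $\sigma\mapsto(\sigma_{ij})$ of $\Gal(\tF/F_0)$ into $\mathrm{PGL}_2(\Lambda)$ such that $\sigma$ fixes $F_j$ if and only if $\sigma_{21}\equiv0\pmod{T^{j+2}}$.
\end{proposition}
\begin{proof}
Put $A_i=x_i^{\kappa-1}$, and define the $\F_\kappa$-linear polynomials
\[\lambda_i(Y)=(A_i+1)(Y^\kappa-Y),\qquad\mu_i(Y)=\frac{A_iY^\kappa+Y}{A_i+1}.\]
We write composition as a product. Expanding shows that $\mu_i\lambda_i$ and $\lambda_i\mu_i$ both have the form $u(Y^{\kappa^2}-Y^\kappa)+Y^\kappa-Y$. For the first, $u=(x_i^\kappa+x_i)^{\kappa-1}$. For the second, $u=A_i^\kappa/(A_i+1)^{\kappa-1}$, which equals $(x_{i+1}^\kappa+x_{i+1})^{\kappa-1}$ by \eqref{eq:gs}. Setting $\varphi_i=\mu_i\lambda_i$, we obtain $\varphi_{i+1}=\lambda_i\mu_i$. With $L_r=\lambda_{r-1}\cdots\lambda_0$, induction gives
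\[L_r\varphi_0=\varphi_rL_r,\qquad\varphi_0^r=\mu_0\cdots\mu_{r-1}L_r.\]

Let $T$ act on the separable closure $F_0^{\rm s}$ by $\varphi_0$. This polynomial is separable of degree $\kappa^2$, so $\ker\varphi_0^r$ is free of rank two over $\Lambda/T^r$. The inverse limit of these kernels is a free $\Lambda$-module of rank two, on which $\Gal(F_0^{\rm s}/F_0)$ acts.

The set $C_r=\ker L_r$ is a submodule of order $\kappa^r$ killed by $T^r$. Since $\ker\lambda_r=\F_\kappa$, we have $C_{r+1}=L_r^{-1}(\F_\kappa)$. Each $\mu_i$ is the identity on $\F_\kappa$, so
\begin{equation}\label{eq:agree}
\varphi_0^r=L_r\quad\text{on }C_{r+1}.
\end{equation}
Thus $T^r$ does not kill $C_{r+1}$. It follows that $C_{r+1}$ is cyclic and $TC_{r+1}=C_r$. The limit of the $C_r$ is therefore a direct summand of rank one. Choose a basis whose first vector spans it. Then $\sigma C_r=C_r$ if and only if $\sigma_{21}\equiv0\pmod{T^r}$.

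If $\sigma$ fixes $F_j$, it fixes the polynomial $L_{j+1}$, so it preserves $C_{j+2}=L_{j+1}^{-1}(\F_\kappa)$. Conversely, suppose that $\sigma$ preserves $C_{j+2}$, and hence every $C_r$ with $r\le j+2$. As $\deg L_r<|C_{r+1}|$, equation \eqref{eq:agree} shows that $\sigma$ fixes $L_r$ for $r\le j+1$. The coefficient of $Y$ in $L_r$ is $\pm\prod_{i<r}(A_i+1)$. So $\sigma$ fixes $A_0,\dots,A_j$. By \eqref{eq:gs}, $x_{i+1}=x_i^\kappa/((A_i+1)(A_{i+1}+1))$, so $\sigma$ fixes $F_j$.

Scalar matrices fix all conjugates of every $F_j$. Conversely, the chosen line has infinitely many conjugates, because $[F_j:F_0]\to\infty$. An element fixing $\tF$ preserves all these lines and is therefore scalar.
\end{proof}

\begin{lemma}\label{lem:jump}
Suppose that $k=1$, or that $k\ge2$ and $j\ge pk$. There is an unramified Galois extension $E/F_j$ inside $\tF$, of degree at most $\kappa^k$, such that:
\begin{enumerate}[\rm(a)]
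\item $EF_{j+k}/E$ is elementary abelian of degree $\kappa^k$;
\item each of $E/F_j$ and $EF_{j+k}/F_{j+k}$ is a tower of at most $\lceil\log_pk\rceil$ elementary abelian extensions, and the two have the same degree.
\end{enumerate}
\end{lemma}
\begin{proof}
For $k=1$ take $E=F_j$. Otherwise, the matrices of $\Gal(\tF/F_j)$ are triangular modulo $T^{j+2}$. So $\chi(\sigma)=\sigma_{11}/\sigma_{22}\bmod T^k$ is a character of this group. Let $E$ be the fixed field of its kernel. The group is pro-$p$, so the image of $\chi$ lies in $(1+T\Lambda)/(1+T^k\Lambda)$. This abelian group has order $\kappa^{k-1}$ and is killed by $p^{\lceil\log_pk\rceil}$. Filtering the image by its successive $p$-th powers gives the tower for $E/F_j$.

An inertia element $\sigma$ satisfies $\sigma^p=1$. Hence $(\sigma_{11}-\sigma_{22})^p\equiv0\pmod{T^{j+2}}$, and so $\chi(\sigma)=1$. Thus $E/F_j$ is unramified. Since $F_{j+k}/F_j$ has a totally ramified place, the two extensions are linearly disjoint. This gives (b) and the degree in (a).

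For $\sigma,\sigma'\in\ker\chi$, matrix multiplication gives
\[\frac{(\sigma\sigma')_{21}}{(\sigma\sigma')_{11}}\equiv\frac{\sigma_{21}}{\sigma_{11}}+\frac{\sigma_{22}}{\sigma_{11}}\cdot\frac{\sigma'_{21}}{\sigma'_{11}}\equiv\frac{\sigma_{21}}{\sigma_{11}}+\frac{\sigma'_{21}}{\sigma'_{11}}\pmod{T^{j+2+k}}.\]
So $\sigma\mapsto T^{-j-2}\sigma_{21}/\sigma_{11}$ is a homomorphism from $\ker\chi$ to the additive group $\Lambda/T^k$. By Proposition~\ref{prop:gal}, its kernel is $\Gal(\tF/EF_{j+k})$. This proves (a).
\end{proof}

\subsection{Jumps}
Fix $n$. For $j\le n$, let $R_j$ be the part of the conorm of $R$ in $F_j$ that is supported on places of type $\tau\le j$ with $2\tau<n$. Then
\begin{equation}\label{eq:R}
B\le R_j\le R_{j'}\quad(j\le j'\le n),\qquad\Diff(F_j/F_0)\le2R_j,\qquad\deg R_n\le(\kappa+1)\kappa^n.
\end{equation}
The bound on the different follows from (T2) and weak ramification.

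Let $j,k$ be as in Lemma~\ref{lem:jump}, with $j+k\le n$. If a place of $F_{j+k}$ of type $\tau$ ramifies over $F_j$, then (T2) gives $2\tau\le j+k-1$. Hence $\tau\le j$ and $2\tau<n$. So $F_{j+k}/F_j$ is unramified outside $\supp R_j$. It follows that every elementary abelian extension in Lemma~\ref{lem:jump} satisfies (P) with $R'=R_j$.

A \emph{jump} from $F_j$ to $F_{j+k}$ applies Lemma~\ref{lem:as} along the path
\[F_j\longrightarrow E\longrightarrow EF_{j+k}\longrightarrow F_{j+k}.\]
It uses the maps $\Theta$ along the first two arrows and the maps $\Theta^{-1}$ along the last. With $e=[E:F_j]$, it turns $e\kappa^k$ functions of $F_j$ into $e$ functions of $F_{j+k}$. It consists of $O(1+\log k)$ moves, whose ranks $h$ add up to at most $3k\log_p\kappa$. By \eqref{eq:R}, it takes $(a,zR_j)$-close spaces to $(a,(z+c_2k)R_{j+k})$-close spaces, for an integer $c_2$ depending only on $q$.

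\subsection{The algorithm}
\begin{theorem}\label{thm:gen}
There is an integer $z$, depending only on $q$, with the following property. Let $a,m$ be positive integers bounded independently of $n$. Then an $(a,zR_n)$-close subspace of $F_n$ can be generated at precision $m$ with $O(Nn^\theta\log^2n)$ operations. For $\theta=1$, the bound improves to $O(Nn)$.
\end{theorem}
\begin{proof}
Define levels $n=j_0>j_1>\dots>j_L=0$ by
\[i_s=n-j_s,\qquad k_s=\max\Big\{1,\Big\lfloor\frac{\min(i_s,j_s)}{p+1}\Big\rfloor\Big\},\qquad j_{s+1}=j_s-k_s.\]
If $k_s\ge2$, then $j_{s+1}\ge pk_s$. So there is a jump from $F_{j_{s+1}}$ to $F_{j_s}$; let $e_s\le\kappa^{k_s}$ be its auxiliary degree. Induction gives $i_s<2^s$ and $k_s\le2^s$. Also $k_s\ge\min(i_s,j_s)/(2p+2)$. Thus $i_s$ grows geometrically until it reaches $n/2$, after which $j_s$ decreases geometrically. In particular, $L=O(\log n)$. Put
\[m_s=mq^s,\qquad S_0=1,\qquad S_s'=\lceil S_s/e_s\rceil e_s\kappa^{k_s},\qquad S_{s+1}=\lceil S_s'/q\rceil.\]
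The algorithm is as follows.

\medskip
\begin{center}\fbox{\begin{minipage}{0.9\textwidth}
\textbf{Algorithm 1.} Input: $S_L$ polynomials in $x$ of degree at most $aq^L$.
\begin{enumerate}[1.]
\item Compute their $m_L$-jets on $F_0$.
\item For $s=L-1,\dots,0$:
\begin{enumerate}[(a)]
\item apply the Frobenius move on $F_{j_{s+1}}$, and keep $S_s'$ of the resulting $m_s$-jets;
\item jump to $F_{j_s}$, and keep $S_s$ of the resulting $m_s$-jets.
\end{enumerate}
\item Return the remaining $m$-jet on $F_n$.
\end{enumerate}
\end{minipage}}\end{center}
\medskip

\emph{Correctness.} The input space is $(aq^L,0)$-close. Apply Lemma~\ref{lem:frob} with $Y=2R_{j_{s+1}}$, followed by the estimate for a jump. By descending induction, the space after stage $s$ is $(aq^s,z_sR_{j_s})$-close, where $z_L=0$ and
\[z_s=\lceil z_{s+1}/q\rceil+2+c_2k_s\le z_{s+1}/q+3+c_22^s.\]
Since $q\ge4$, we get $z_0\le\sum_{s\ge0}(3+c_22^s)q^{-s}$. This bound depends only on $q$.

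\emph{Volume.} Let $v_s=S_sm_s\kappa^{j_s}$. The moves preserve volume, so only the two roundings contribute:
\[v_{s+1}\le v_s+(1+q)m\kappa^n\cdot q^s\kappa^{k_s-i_s}.\]
We have $k_s-i_s\le1-i_s/2$. The terms $q^s\kappa^{k_s-i_s}$ with $i_s\le n/2$ have bounded sum, because $i_s$ grows geometrically in that range. The other terms add up to at most $Lq^L\kappa^{1-n/4}=o(1)$. Hence every move acts on volume $O(N)$.

\emph{Cost.} All precisions are $n^{O(1)}$, so $M(m_s)/m_s=O(\log^2n)$. Step 1 costs $O(N\log^3n)$. There are $O(\log^2n)$ moves, and their ranks $h$ add up to $O(\sum_sk_s)=O(n)$. By Lemmas~\ref{lem:as} and~\ref{lem:frob}, the total cost is $O(N(\sum h^\theta+\log^4n))$. Finally, $\sum h^\theta=O(n^\theta\log^2n)$, and $\sum h=O(n)$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main:1}]
Put $D=G-K$ and $Z=zR_n$. In both cases $\deg D=\Theta(\kappa^n)$. Moreover, $D$ satisfies the hypotheses of Lemma~\ref{lem:onto}; in case (ii) this uses that $F_n$ is ordinary. Since $\deg Z=O(\kappa^n)$, we can choose a power $m$ of $q$, independent of $n$, such that $G'=K+mD$ satisfies
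\[\deg G'\ge4\deg Z+(8\kappa+6)\kappa^n.\]
The integer $a$ given by Lemma~\ref{lem:mult} is bounded independently of $n$. Use two independent copies of Algorithm 1, multiply their outputs by $w_0$ and $w_1$, and add. This generates, at precision $m$, a space $\cV_1$ with
\[\cL(G'-2Z)\subseteq\cV_1\subseteq\cL(G').\]

Do the same for the divisor $\iota G'$, and then apply $\iota$. On jets, $\iota$ permutes the places and changes the local parameters. This costs $O(N)$, because $m$ is constant. We obtain a space $\cV_2$ with
\[\cL(G'-2\iota Z)\subseteq\cV_2\subseteq\cL(G').\]
The places in $Z$ have type less than $n/2$. By (T3), those in $\iota Z$ have type greater than $n/2$. The supports are disjoint, so \eqref{eq:sum} gives $\cV_1+\cV_2=\cL(G')$.

Lemma~\ref{lem:last} now yields an encoder whose cost is that of four runs of Algorithm 1, plus $O(N)$. Recall that $n=\Theta(\log N)$. Taking $\theta=1$ gives $O(N\log N)$. Taking $1/2<\theta<1/2+\varepsilon$, as Theorem~\ref{thm:kron} allows, gives $O(N(\log N)^{1/2+\varepsilon})$.
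\end{proof}

\section{Example: codes with an explicit generator matrix}\label{sec:explicit}
We now apply the Cartier operator once, directly to monomials. Put $d=\kappa^n$, and let $m$ be the least power of $q$ with $m\ge n\log n$. Let $W_0$ be the span of the $\ell$ differentials
\begin{equation}\label{eq:base}
\frac{dx}{x-\beta}\quad(\beta\in\Omega),\qquad x^{ma}\,\frac{dx}x\quad(1\le a\le\ell-\kappa).
\end{equation}
Put $W_j=\bigoplus_{0\le i<\kappa}x_j^iW_{j-1}$, so that $\dim W_n=\ell d$. We encode $\omega\in W_n$ by
\begin{equation}\label{eq:code}
\omega\longmapsto\big(\text{coefficient of }t^{m-1}\text{ in the expansion of }\omega/dx\text{ at }P\big)_{P\in\cP}.
\end{equation}
By \eqref{eq:dec}, this is the vector of values of $\cC_m(\omega)/dx$.

\begin{lemma}\label{lem:inj}
The operator $\cC_m$ is injective on $W_n$.
\end{lemma}
\begin{proof}
It sends the differentials \eqref{eq:base} to $dx/(x-\beta)$ and $x^a\,dx/x$, which are linearly independent. So it is injective on $W_0$. Assume that it is injective on $W_{j-1}$.

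By \eqref{eq:gs}, the element $x_j^q-x_j=(x_j^\kappa+x_j)^\kappa-(x_j^\kappa+x_j)$ lies in $F_{j-1}$. Hence $x_j=x_j^m+u$ for some $u\in F_{j-1}$. Let $\omega=\sum_{i\le i_0}x_j^i\omega_i$, with $\omega_i\in W_{j-1}$, $\omega_{i_0}\ne0$ and $i_0<\kappa$. Then
\[\cC_m(\omega)=\sum_{r\le i\le i_0}\binom ir x_j^r\,\cC_m(u^{i-r}\omega_i).\]
This is a polynomial in $x_j$ whose coefficients are differentials of $F_{j-1}$. It has degree $i_0<\kappa$ and leading coefficient $\cC_m(\omega_{i_0})\ne0$. Thus it is nonzero.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main:2}]
The field $F_n$ is obtained from $\F_q(x_j)$ by $n$ extensions of degree at most $\kappa$. So the pole divisor of $x_j$ has degree at most $d$. Let $H$ be $\kappa-1$ times the sum of the pole divisors of $x_1,\dots,x_n$. Then $\deg H\le(\kappa-1)nd$, and $H$ lies above $R$.

Logarithmic differentials have at most simple poles. Hence $\omega\in W_n$ is regular away from $R$, and at a place $P$ above $R$ its pole order is at most $1+H_P+m(\ell-\kappa)B_P$. Here subscripts denote coefficients of divisors. By \eqref{eq:cart}, the pole order of $\cC_m(\omega)$ at $P$ is at most $1+\lfloor H_P/m\rfloor+(\ell-\kappa)B_P$. These bounds do not depend on $\omega$, so the image of \eqref{eq:code} is a subcode of an AG code.

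If $\omega\ne0$, then $\cC_m(\omega)\ne0$ by Lemma~\ref{lem:inj}. By \eqref{eq:genus}, its number of zeros in $\cP$ is at most
\[2g-2+r_{F_n}+\frac{\deg H}m+(\ell-\kappa)d\le(\ell+\kappa)d+\frac{(\kappa-1)nd}m.\]
For large $n$ this is less than $N=(q-\kappa)d$. Thus \eqref{eq:code} is injective, the rate is $\rho=\ell/(q-\kappa)$, and
\[\rho+\delta\ge1-\frac1{\kappa-1}-\frac n{\kappa m}=1-\frac1{\kappa-1}-o(1).\]

It remains to bound the cost. Index the places by their coordinates $(x_0(P),\dots,x_n(P))$. Given the expansion of $x_{j-1}$ modulo $t^m$, compute the right-hand side of the equation for $x_j$ in \eqref{eq:gs}, and let $w$ be this series without its constant term. Then
\[x_j=x_j(P)+w-w^\kappa+w^{\kappa^2}-\cdots.\]
This takes $O(M(m))$ operations. An entry of the generator matrix is a coefficient of $x_1^{i_1}\cdots x_n^{i_n}$ times one of the differentials \eqref{eq:base}. So it costs $O(nM(m))=(\log N)^{2+o(1)}$ operations.

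A message consists of $\ell$ polynomials in $x_1,\dots,x_n$, of degree less than $\kappa$ in each variable. Compute their $m$-jets by the recursion $f=\sum_ix_j^if_i$. At level $j$ there are $O(\kappa^{n-j})$ functions and $O(\kappa^j)$ places. The total cost, including all expansions of the $x_j$, is $O(nNM(m))=N(\log N)^{2+o(1)}$.
\end{proof}

\section{Other towers}\label{sec:other}
The Frobenius idea needs no Galois structure. The next theorem applies, for example, to the towers of \cite{BBGS} over non-prime fields.

\begin{theorem}\label{thm:other}
Let $F_0\subset F_1\subset\cdots$ be function fields as in Subsection~\ref{ss:ff}. Suppose that $2\le[F_{j+1}:F_j]\le e_0$, $g_{F_j}\le\gamma d_{F_j}$ and $g_{F_j}\to\infty$, for fixed integers $e_0,\gamma$. Then every code $C(\cP_{F_n},G)$ of length $N$ with $(2+2/p)g_{F_n}\le\deg G<N$ can be encoded with $O(N\log N(\log\log N)^2)$ operations.
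\end{theorem}

We replace the earlier moves by slightly redundant ones that leave no error. Let $X$ be the curve of $F=F_j$, and put $d=d_F$. Let $\psi:Y\to X$ be either the covering given by $F_{j+1}$, or the Frobenius morphism $X\to X$ given by $f\mapsto f^{q^2}$. Put $e=\deg\psi$ and $\mathcal T=\psi_*\cO_Y$. Define vector bundles on $X$ by $(U,W)=(\cO^e,\mathcal T)$ for the covering, and $(U,W)=(\mathcal T,\cO^e)$ for the Frobenius.

\begin{lemma}\label{lem:chain}
There are constants $c,c'$, depending only on $q,e_0,\gamma$, and maps $\Theta_0,\Theta_1:U\to W(cB)$, such that for $r\ge1$ and $a\ge c'r$ the map
\[H^0(U(aB))^{r+1}\to H^0(W((a+c)B))^r,\qquad(u_0,\dots,u_r)\mapsto(\Theta_0u_{i-1}+\Theta_1u_i)_{1\le i\le r}\]
is surjective.
\end{lemma}
\begin{proof}
Let $\deg A\ge2\gamma d$. Then $H^1(\mathcal T(A))=H^1(Y,\psi^*A)=0$. Also $H^1(\mathcal T^\vee(A))$ is dual to $H^0(Y,\psi^*(K-A))=0$. Hence both $W(A)$ and $\mathcal Hom(U,W)(A)$ have trivial $H^1$. Riemann--Roch gives $|\deg\mathcal T|\le(\gamma+1)ed$.

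Put $b=2\gamma+1$. By this vanishing, there is $\Theta_0:U\to W(bB)$ invertible along $B$. Its determinant divisor $Y_0$ has degree at most $(3\gamma+2)ed$. Put $c=b+(3\gamma+2)\max(e_0,q^2)$. By the same vanishing, there is $\Theta_1:U\to W(cB)$ invertible along $Y_0+B$. View $\Theta_0$ as a map to $W(cB)$. The determinant divisors $Z_0,Z_1$ of the two maps are then disjoint and have degree $O(d)$. Moreover, $\Theta_i^{-1}$ maps $W(cB-Z_i)$ into $U$.

Write $W'=W((a+c)B)$. Given $w_1,\dots,w_r\in H^0(W'(-rZ_0))$, set $u_r=0$ and $u_{i-1}=\Theta_0^{-1}(w_i-\Theta_1u_i)$. Descending induction shows that $u_i\in H^0(U(aB-iZ_0))$. So the image contains $H^0(W'(-rZ_0))^r$. By symmetry it contains $H^0(W'(-rZ_1))^r$. These two spaces span the target once $H^1(W'(-rZ_0-rZ_1))=0$. This holds for $a\ge c'r$ with a suitable constant $c'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:other}]
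For a covering, the $\Theta_i$ map $\cL_{F_j}(aB)^e$ to $\cL_{F_{j+1}}((a+c)B)$ and preserve precision. For the Frobenius, they map $\cL_{F_j}(q^2aB)$ to $\cL_{F_j}((a+c)B)^{q^2}$ and take precision $q^2m$ to precision $m$. In both cases they act at each place of $\cP_{F_j}$ by an $e\times e$ matrix over $\F_q[t]/(t^m)$. So they cost $O(M(m)/m)$ operations per unit of volume.

We generate $\cL_{F_n}(aB)$ at precision $m$, for constants $a$ and $m$. We list the moves from the top down, stopping at $F_0$. Stage $s=0,1,\dots$ consists of $2^s$ covering moves followed by one Frobenius move, all with output precision $mq^{2s}$. For each move, split the required outputs into groups of at most $4^s$ blocks, a block being one section of the twisted bundle $W$. Apply Lemma~\ref{lem:chain} to each group.

Each move lowers the coefficient of $B$ by $c$, and a Frobenius move then multiplies it by $q^2$. The series $\sum_s(2^s+1)cq^{-2s}$ converges. So, if $a$ exceeds a constant, the coefficients in stage $s$ lie between $aq^{2s}/2$ and $aq^{2s}$, and the lemma applies.

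In stage $s$, the input volume of a move is at most $1+4^{-s}$ times its output volume, plus a rounding term $O(mq^{2s}d_{F_j})$. Here $d_{F_j}\le2^{1-2^s}d_{F_n}$. Hence all volumes are $O(N)$. There are $O(n)=O(\log N)$ moves, and all precisions are $n^{O(1)}$. Including the expansion of the input polynomials on $F_0$, the cost is $O(N\log N(\log\log N)^2)$.

By the Hurwitz formula, $(g_{F_n}-1)/d_{F_n}$ is nondecreasing. Thus $D=G-K$ has degree $\Theta(d_{F_n})$. Take $m$ to be a large constant power of $q$, and apply Lemma~\ref{lem:mult} with $Z=0$ and $G'=K+mD$. The resulting $a$ is bounded and is as large as required. Lemma~\ref{lem:last} completes the proof.
\end{proof}

\end{document}
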